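\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Hyperbolic volume of Brownian braids]{Hyperbolic volume of Brownian braids and Weil--Petersson degree of holomorphic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

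\begin{abstract}
We find the exact growth rate of the hyperbolic volume of Brownian braids with any number of strands. The closure of the braid traced up to time $t$ by $n\geq 3$ independent planar Brownian motions is a hyperbolic link with probability tending to one, and its volume divided by $\log t$ converges in probability to $\pi(n-1)(n-2)/8$. The eigenvalues of a complex Brownian $n\times n$ matrix obey the same law. For $n$ Brownian loops on a closed surface of genus $g$ and area $A$, the volume per unit time tends to $\pi^2n(2g-3+n)/2A$. These laws follow from a formula for Brownian motion on the K\"ahler base of a holomorphic family of Riemann surfaces, which expresses the growth rate of the volume of the mapping torus as a Weil--Petersson intersection number.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Points moving at random in the plane trace out a braid, and it is an old problem of probability theory and polymer physics to say how fast this braid becomes entangled. For linking numbers the answer is classical. By the theorem of F.~Spitzer \cite{Sp}, extended by J.~Pitman and M.~Yor \cite{PY}, Brownian winding numbers are of order $\log t$ and have Cauchy limit laws. Non-abelian information is available for three strands, where the shape of the configuration is a single Brownian path on the thrice-punctured sphere and uniformization applies \cite{LM,Gr}. With more strands this reduction is lost, and much of the non-abelian theory has relied on simulations and on simplified models of the braid group \cite{Ne,NGV}.

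The same problem arises for random 3-manifolds, whose complexity is measured by hyperbolic volume. N.~Dunfield and W.~Thurston \cite{DT} conjectured that the volume of a manifold glued by a random mapping class grows linearly, and I.~Rivin \cite{Ri} studied this growth numerically for mapping tori. G.~Viaggi \cite{Vi} proved a law of large numbers for finitely supported random walks on the mapping class group of a closed surface. His theorem gives the existence of a growth constant but not its value, and we know of no published evaluation of such a constant.

In this paper we prove the law of large numbers for Brownian braids, whose increments are unbounded, and we evaluate the constant for every number of strands. Throughout, Brownian motion has generator $\frac12\Delta$.

Let $n\geq3$ independent planar Brownian motions start at distinct points. Ordering the points by their real parts at time $t$, and in any fixed way at time $0$, we get a braid $\beta_t$. Let $L_t\subset S^3$ be its closure. Our first result, Theorem \ref{planar}, says that $L_t$ is hyperbolic with probability tending to one and that
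\begin{equation}\label{I}
\frac{\vol(S^3\setminus L_t)}{\log t}\longrightarrow\frac{\pi}{8}\,(n-1)(n-2)\quad\text{in probability}.
\end{equation}
So the volume lives on Spitzer's scale, but its limit is deterministic. The same formula holds for the eigenvalues of an $n\times n$ matrix with independent complex Brownian entries, although these are strongly correlated.

Our second result, Theorem \ref{surface}, concerns a closed oriented Riemannian surface $\Sigma$ of genus $g$ and area $A$. Let $n\geq1$ and $2g-3+n>0$. The graphs of $n$ independent Brownian loops of duration $t$ form a link $L_t$ in $\Sigma\times S^1$, and
\begin{equation}\label{II}
\frac{\vol\bigl((\Sigma\times S^1)\setminus L_t\bigr)}{t}\longrightarrow\frac{\pi^2\,n\,(2g-3+n)}{2A}\quad\text{in probability}.
\end{equation}
The metric enters only through its area.

Both laws are consequences of our third result. Let $B$ be the complement of a proper analytic subset in a compact K\"ahler manifold $(\bar B,\omega)$ of complex dimension $r$. Consider a holomorphic family of Riemann surfaces of finite type over $B$, with classifying map $f$ and non-elementary monodromy. Over a Brownian loop of duration $t$ the family is a fibered 3-manifold $M_t$. Theorem \ref{main} states that
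\begin{equation}\label{III}
\frac{\vol(M_t)}{t}\longrightarrow v(f)=\frac r2\;\frac{\int_B f^*\omega_{WP}\wedge\omega^{r-1}}{\int_B\omega^r}\quad\text{in probability},
\end{equation}
where $\omega_{WP}$ is the Weil--Petersson form. The limit is cohomological, and in examples it is computed from the degree of the Mumford class $\kappa_1$ on a curve.

Formula \eqref{III} is an analog of the formula of M.~Kontsevich and G.~Forni for the sum of Lyapunov exponents of the Hodge bundle \cite{Ko,Fo,EKZ}, and of its version for Brownian motion on K\"ahler manifolds due to J.~Daniel and B.~Deroin \cite{DD}. From these works we take the idea of computing a growth rate as the mean Laplacian of a potential. Our potential is the renormalized volume of quasi-Fuchsian manifolds. By the results of L.~Takhtajan and L.-P.~Teo \cite{TT} it is a K\"ahler potential for $\omega_{WP}$, and its differential is a Schwarzian derivative. It was applied to mapping tori by S.~Kojima and G.~McShane \cite{KM} and by J.~Brock and K.~Bromberg \cite{BB}. The comparison of a random mapping torus with a quasi-Fuchsian manifold is also the strategy of \cite{Vi}.

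It\^o's formula gives the exact drift of the renormalized volume when one conformal boundary is fixed and the other one diffuses. The difficulty is in closing the path. In a mapping torus the role of the fixed boundary is played by an invariant lamination of the monodromy. This lamination depends on the entire path, so that It\^o's formula does not apply. We use the ending lamination theorem to show that the increments of the potential forget the fixed boundary, uniformly over a set which contains all the boundaries that we need. Punctures are then handled by branched covers and Dehn filling. The method depends on the holomorphic structure, and it does not evaluate the constants for finitely supported random walks.

Section 2 collects the properties of the renormalized volume and proves three deterministic lemmas. In Section 3 we compute the drift and show that the Brownian path escapes to the boundary of the curve graph. Formula \eqref{III} is proved for closed fibers in Section 4 and for punctured fibers in Section 5. In Section 6 we deduce \eqref{I} and \eqref{II}.

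\section{Renormalized volume}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, $3g-3+n>0$. Denote by $\T=\T(S)$ its Teichm\"uller space and by $\Mod(S)$ its mapping class group, which may permute the punctures. For pseudo-Anosov $\vp\in\Mod(S)$ let $\vol(\vp)$ be the hyperbolic volume of the mapping torus, and put $\vol(\vp)=0$ for other $\vp$. A subgroup of $\Mod(S)$ is \emph{non-elementary} if it contains two pseudo-Anosov elements with no common invariant foliation.

The Weil--Petersson norm of a harmonic Beltrami differential on $X\in\T$ is given by $\|\mu\|^2=\int_X|\mu|^2\sigma$, where $\sigma$ is the area form of the complete metric of curvature $-1$. If $G_{j\bar k}$ is the matrix of this metric in holomorphic coordinates $z_j$, then $\omega_{WP}=\frac i2\sum G_{j\bar k}\,dz_j\wedge d\bar z_k$. The corresponding distance is $d_{WP}$.

In the rest of this section $S$ is closed. Constants denoted by $C$ depend only on $S$.

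\subsection{The potential}
For $X,Y\in\T$ let $Q(X,Y)$ be the quasi-Fuchsian manifold whose conformal boundary consists of $X$ and the mirror image of $Y$. Let $q(X,Y)$ be the difference of the quasi-Fuchsian and the Fuchsian projective connections on $X$. It is a holomorphic quadratic differential, and hence a cotangent vector at $X$. Let $V(X,Y)$ be the renormalized volume of $Q(X,Y)$, with the additive constant chosen so that $V(X,X)=0$. Up to a constant, $-4V$ is the classical Liouville action of \cite{TT}; see also \cite{KS}. The function $V$ is smooth and invariant under the diagonal action of $\Mod(S)$. We use the following known properties.
\begin{itemize}
\item[\textbf{V1}] For fixed $Y$ one has $\pa V=\frac12q(X,Y)$ and $i\pa\bar\pa V=\frac12\omega_{WP}$ \cite{TT}.
\item[\textbf{V2}] The Kraus--Nehari inequality $|q(X,Y)|\leq\frac32\sigma$ holds. Hence the Weil--Petersson norm of the differential of $V(\,\cdot\,,Y)$ is at most a constant $C_0$, independent of $Y$.
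\item[\textbf{V3}] One has $d_{WP}(X,Y)\leq C\,V(X,Y)+C$.
\item[\textbf{V4}] If $\vp$ is pseudo-Anosov, then $V(X,\vp^{-2k}X)/2k\to\vol(\vp)$ as $k\to\infty$.
\end{itemize}
For the volume of the convex core in place of $V$, property \textbf{V3} is proved in \cite{Br2} and \textbf{V4} in \cite{KM,BB}. The two volumes differ by a bounded amount \cite{Sch}.

Put
\[
b_Y(X,X')=V(X',Y)-V(X,Y).
\]
These are the horofunctions studied by H.~Masai \cite{Mas}. They are additive along chains of points, and by \textbf{V2}
\begin{equation}\label{lip}
|b_Y(X,X')|\leq C_0\,d_{WP}(X,X').
\end{equation}

\begin{lemma}\label{telescope}
For every pseudo-Anosov $\vp$ and every $X\in\T$,
\[
|\vol(\vp)-V(\vp X,X)|\leq\sup_{k\geq0}\,\bigl|b_{\vp^{-k}X}(X,\vp X)-b_X(X,\vp X)\bigr|.
\]
\end{lemma}
\begin{proof}
By the invariance of $V$,
\[
b_{\vp^{-k}X}(X,\vp X)=V(X,\vp^{-k-1}X)-V(X,\vp^{-k}X).
\]
By \textbf{V4}, the averages of these numbers over $0\leq k<2m$ tend to $\vol(\vp)$ as $m\to\infty$. It remains to note that $b_X(X,\vp X)=V(\vp X,X)$.
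\end{proof}

\subsection{The curve graph}
Let $\Cu$ be the curve graph of $S$. The shortest closed geodesics of $X\in\T$ form a finite subset of $\Cu$ of uniformly bounded diameter. Let $d_\Cu(X,Y)$ be the Hausdorff distance between the subsets belonging to $X$ and $Y$. This is an invariant pseudometric on $\T$. Since $(\T,d_{WP})$ is quasi-isometric to the pants graph \cite{Br2}, we have
\begin{equation}\label{coarse}
d_\Cu\leq C\,d_{WP}+C.
\end{equation}
The Gromov products $(Y|Z)_X=\frac12\bigl(d_\Cu(X,Y)+d_\Cu(X,Z)-d_\Cu(Y,Z)\bigr)$ satisfy
\begin{equation}\label{sum}
(Y|Z)_X+(Y|X)_Z=d_\Cu(X,Z).
\end{equation}
The graph $\Cu$ is Gromov hyperbolic \cite{MM}, so there is $\delta>0$ such that
\begin{equation}\label{hyp}
(Y|Z)_X\geq\min\{(Y|W)_X,(W|Z)_X\}-\delta
\end{equation}
for all $X,Y,Z,W\in\T$. We say that a sequence in $\T$ converges to $\eta\in\pa\Cu$ if its shortest geodesics do.

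Put $\tau(\vp)=\lim_{k\to\infty}d_\Cu(X,\vp^kX)/k$. Periodic and reducible classes have bounded orbits in $\Cu$. Therefore $\vp$ is pseudo-Anosov whenever $\tau(\vp)>0$. We need the following form of a standard fact about hyperbolic spaces.

\begin{lemma}\label{chain}
Suppose that $(\vp^{-1}X|\vp X)_X\leq R$ and $L=d_\Cu(X,\vp X)>2R+2\delta$. Then $\tau(\vp)\geq L-2R-2\delta$. Moreover, every $Z$ with $(\vp^{-1}X|Z)_X\leq R$ satisfies
\[
(\vp^{-k}X|Z)_X\leq R+\delta\quad\text{for all }k\geq0.
\]
\end{lemma}
\begin{proof}
We prove the second assertion by induction. It is trivial for $k=0$. Assume it for $k$, take $Z=\vp X$, and apply $\vp^{-1}$. This gives $(\vp^{-k-1}X|X)_{\vp^{-1}X}\leq R+\delta$, so that by \eqref{sum}
\[
(\vp^{-k-1}X|\vp^{-1}X)_X\geq L-R-\delta>R+\delta.
\]
If some $Z$ had $(\vp^{-k-1}X|Z)_X>R+\delta$, then \eqref{hyp} would give $(\vp^{-1}X|Z)_X>R$. This proves the assertion for $k+1$.

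For $Z=\vp X$ the inequality just proved reads
\[
d_\Cu(X,\vp^{k+1}X)\geq d_\Cu(X,\vp^kX)+L-2R-2\delta,
\]
and the bound on $\tau(\vp)$ follows.
\end{proof}

\subsection{Continuity at infinity}

\begin{lemma}\label{forget}
If the sequences $Y_k$ and $Y'_k$ converge to the same point $\eta\in\pa\Cu$, then $b_{Y_k}(X,X')-b_{Y'_k}(X,X')\to0$ for all $X,X'\in\T$.
\end{lemma}
\begin{proof}
Fix $Z\in\T$. It is a known consequence of the ending lamination theorem that $q(Z,Y_k)$ has a limit which depends only on $Z$ and $\eta$. We recall the argument.

The sequence is bounded by \textbf{V2}. A subsequential limit $q$ is a point of the closed Bers slice. Its holonomy defines a hyperbolic manifold $Q$, which is an algebraic limit of the $Q(Z,Y_k)$ and has $Z$ as a component of its conformal boundary. Let $\alpha_k$ be a shortest geodesic of $Y_k$. Its length in $Q(Z,Y_k)$ is bounded, by Bers' inequality, while its length $\ell_Z(\alpha_k)$ in $Z$ tends to infinity. By Klarreich's theorem \cite{Kl}, $\eta$ is a minimal filling lamination, and every limit point of the measured laminations $\alpha_k/\ell_Z(\alpha_k)$ has support $\eta$. Thurston's length function is jointly continuous in the representation and the lamination \cite{Br1}, so such a limit point has length zero in $Q$. Thus $\eta$ is not realizable in $Q$, and it is the ending lamination of the second end. By the ending lamination theorem \cite{BCM}, the marked manifold $Q$ is determined by $Z$ and $\eta$. A projective structure on $Z$ is determined by its holonomy, so $q$ is determined as well.

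It follows that $q(Z,Y_k)-q(Z,Y'_k)\to0$ for every $Z$. Now integrate the first formula in \textbf{V1} along a smooth path from $X$ to $X'$, and use \textbf{V2} and dominated convergence.
\end{proof}

\section{Brownian motion in a holomorphic family}

\subsection{Set-up}
Let $\bar B$ be a compact connected K\"ahler manifold of complex dimension $r$, with K\"ahler form $\omega$ and volume form $\omega^r/r!$. Let $B$ be the complement of a proper analytic subset, and let $\tilde B$ be its universal cover. A holomorphic family of Riemann surfaces of type $S$ over $B$ is described by its monodromy and its equivariant holomorphic classifying map,
\[
\rho:\Ga\to\Mod(S),\qquad f:\tilde B\to\T(S).
\]
Usually $\Ga=\pi_1(B)$. For the sake of Section 5 we allow $\Ga$ to be any group which acts on $\tilde B$ through a surjection onto $\pi_1(B)$ with finite kernel. We always assume that $\rho(\Ga)$ is non-elementary.

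The form $f^*\omega_{WP}$ descends to $B$. Define a function $e\geq0$ on $B$ by
\begin{equation}\label{energy}
e\,\omega^r=\frac r2\,f^*\omega_{WP}\wedge\omega^{r-1}.
\end{equation}
At a point where $\omega=\frac i2\sum dz_j\wedge d\bar z_j$ we have $e=\frac12\sum\|\pa f/\pa z_j\|^2$. The number $v(f)$ in \eqref{III} is the mean value of $e$.

\begin{remark}
This mean value is finite. Indeed, by Royden's theorem $f$ does not increase distances from the Kobayashi metric to the Teichm\"uller metric, and a multiple of the latter dominates the Weil--Petersson metric. Pass to a modification of $\bar B$ in which the complement of $B$ is a normal crossing divisor. There $f^*\omega_{WP}$ is locally bounded by a multiple of the Poincar\'e metric of a punctured polydisc, so it is integrable. By the Skoda--El~Mir theorem it extends to a closed current on $\bar B$. Hence $v(f)$ depends on $\omega$ only through its cohomology class.
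\end{remark}

Let $x_t$ be Brownian motion on $\bar B$ with $x_0\in B$. Proper analytic subsets are polar, so $x_t$ stays in $B$. Fix a Borel set $F\subset\tilde B$ which projects bijectively onto $B$. Let $\tilde x_t$ be the lift with $\tilde x_0\in F$, and put
\[
X_t=f(\tilde x_t).
\]
Define $w_t\in\Ga$ by $\tilde x_t\in w_tF$, using a fixed set-theoretic section of $\Ga\to\pi_1(B)$. Thus $w_t$ is the class of the Brownian path closed up by preassigned arcs.

Other ways of closing the path multiply $\rho(w_t)$ by a random element $h_t\in\Mod(S)$. The family $h_t$ is \emph{tight} if for every $\vep>0$ some finite subset of $\Mod(S)$ contains $h_t$ with probability at least $1-\vep$ for all large $t$. No independence from the path is required.

We mostly work with the \emph{stationary motion} $(x_t)_{t\in\RR}$, for which $x_0$ is distributed according to the normalized volume. It is ergodic and has the following properties.
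\begin{itemize}
\item[\textbf{B1}] For every $s$, the processes $(\rho(w_s)^{-1}X_{s+t})_t$ and $(\rho(w_s)^{-1}X_{s-t})_t$ have the same law as $(X_t)_t$.
\item[\textbf{B2}] There is $K$ such that the heat kernel of $\bar B$ with respect to the normalized volume satisfies $p_t\leq K$ for $t\geq1$. Hence, if two time intervals are separated by a gap of length at least $1$, the joint law of the two parts of the path is at most $K$ times the product of their laws.
\end{itemize}
In the rest of this section $S$ is closed and the motion is stationary.

\subsection{The drift}

\begin{proposition}\label{drift}
We have $V(X_t,X_0)/t\to v(f)$ in $L^1$, and $\E\,d_{WP}(X_0,X_1)<\infty$.
\end{proposition}
\begin{proof}
Condition on $x_0$ and consider the smooth function $u=V(f(\,\cdot\,),X_0)$ on $\tilde B$. Since $f$ is holomorphic and $\omega$ is K\"ahler, \textbf{V1} gives
\[
\tfrac12\Delta u\;\omega^r=r\,i\pa\bar\pa u\wedge\omega^{r-1}=e\,\omega^r.
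\]
By \textbf{V2} we have $|\nabla u|^2\leq Ce$. It\^o's formula now reads
\[
V(X_t,X_0)=N_t+\int_0^te(x_s)\,ds,
\]
where $N_t$ is a local martingale with $N_0=0$ and with quadratic variation at most $C\int_0^te(x_s)\,ds$. By stationarity, the expectation of this bound is $Cv(f)t$. So $N_t$ is a martingale and $\E N_t^2\leq Cv(f)t$. The first assertion follows from the ergodic theorem. We also get $\E\,V(X_1,X_0)=v(f)$, and \textbf{V3} gives the second assertion.
\end{proof}

\subsection{Escape to infinity}
We use the theorem of J.~Maher and G.~Tiozzo \cite{MT} for the action on $\Cu$. It says that a random walk whose step distribution has a non-elementary subgroup as its support converges almost surely to a point of $\pa\Cu$, that the law of the limit has no atoms, and that the distance travelled in $k$ steps, divided by $k$, has positive lower limit almost surely. No moment condition is needed.

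\begin{proposition}\label{escape}
Almost surely the sequence $X_0,X_1,X_2,\dots$ converges to a point of $\pa\Cu$, and the law of this point has no atoms. The same holds for $X_0,X_{-1},X_{-2},\dots$.
\end{proposition}
\begin{proof}
We extract a random walk by the splitting method \cite{Nu}. Let $U\subset\tilde B$ be a small ball whose compact closure embeds in $B$. The time-one transition density on $\tilde B$ is positive and continuous. So for some $a>0$ it is at least $2a/\vol(U)$ on $U\times U$. The chain $(\tilde x_j)_{j\geq0}$ can therefore be realized as follows. From a point of a translate $\gamma U$, with probability $a$ it makes a \emph{marked} step to a uniformly distributed point of $\gamma U$. Otherwise it moves according to the residual kernel, whose density is everywhere positive.

The projected chain on $B$, together with the marks, is stationary and ergodic. Let $0<t_0<t_1<\dots$ be the times at which marked steps end. Then $t_k/k$ almost surely has a finite positive limit. Define $\gamma_k\in\pi_1(B)$ by $\tilde x_{t_k}\in\gamma_kU$. The point $\gamma_k^{-1}\tilde x_{t_k}$ is uniform in $U$ and independent of the earlier history, while $\gamma_k$ is determined by that history. Hence the increments $\gamma_k^{-1}\gamma_{k+1}$ are independent and identically distributed. Their law has full support, by the positivity of the kernels.

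Lift $\gamma_0$ and the increments to $\Ga$ by independent uniform choices, and keep the notation $\gamma_k$ for the products. Fix $O\in f(U)$. By \cite{MT}, the sequence $\rho(\gamma_k)O$ converges to a point of $\pa\Cu$ whose law has no atoms, and $\liminf d_\Cu(O,\rho(\gamma_k)O)/k>0$. The same is true of the sequence $X_{t_k}$, which stays at bounded distance from it.

It remains to treat the intermediate times. Put $\Lambda_m=\sum_{0\leq j<m}d_\Cu(X_j,X_{j+1})$. By Proposition \ref{drift}, inequality \eqref{coarse} and the ergodic theorem, $\Lambda_m/m$ almost surely has a finite limit. So for $t_k\leq j\leq t_{k+1}$,
\[
d_\Cu(X_{t_k},X_j)\leq\Lambda_{t_{k+1}}-\Lambda_{t_k}=o(k).
\]
Hence $(X_{t_k}|X_j)_O\geq d_\Cu(O,X_{t_k})-o(k)\to\infty$, and the whole sequence $X_j$ has the same limit. The assertion about negative times follows from \textbf{B1}.
\end{proof}

\section{Volume of the mapping torus}

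In this section $S$ is closed.

\subsection{Closing the path}
Consider the stationary motion. Fix $h\in\Mod(S)$, and for integers $m\geq3$ put
\[
\vp_m=\rho(w_m)h.
\]
By \textbf{B1}, the reversed path $X'_i=\rho(w_m)^{-1}X_{m-i}$, $0\leq i\leq m$, has the same law as $(X_i)_{0\leq i\leq m}$. We have
\begin{equation}\label{gap}
\vp_m^{-1}X_0=h^{-1}X'_m,\qquad d_{WP}(X_m,\vp_mX_0)=d_{WP}(X'_0,hX_0).
\end{equation}
The laws of $X_0$ and of $X'_0$ do not depend on $m$. So the distances in \eqref{gap} are bounded in probability, and so are the corresponding distances $d_\Cu$.

\begin{lemma}\label{tight}
The random variables
\[
R_m=\max\bigl\{(\vp_m^{-1}X_0|Z)_{X_0}\;:\;Z\in\{X_0,\dots,X_m,\vp_mX_0\}\bigr\}
\]
are bounded in probability.
\end{lemma}
\begin{proof}
By the remark after \eqref{gap}, we may omit $Z=\vp_mX_0$. Let $(X''_i)$ be an independent copy of $(X_i)$. By Proposition \ref{escape}, the sequences $h^{-1}X''_i$ and $X_j$ almost surely converge to distinct points of $\pa\Cu$. Hence
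\[
\sup_{i,j\geq0}\,(h^{-1}X''_i|X_j)_{X_0}<\infty\quad\text{almost surely}.
\]
Put $l=\lfloor m/3\rfloor$. The points $X_0,\dots,X_l$ depend only on the path $x_t$ over $[0,l]$, and $X'_l$ depends only on the path over $[m-l,m]$. By \textbf{B2}, the variables
\[
R'_m=\max_{0\leq j\leq l}\,(h^{-1}X'_l|X_j)_{X_0}
\]
are bounded in probability. Proposition \ref{escape} also shows that, in probability,
\[
\min_{l\leq j\leq m}(X_l|X_j)_{X_0}\to\infty\quad\text{and}\quad(h^{-1}X'_l|h^{-1}X'_m)_{X_0}\to\infty.
\]
For the second limit we moved the base point from $h^{-1}X'_0$ to $X_0$, by a distance which is bounded in probability. When both of these quantities exceed $R'_m+2\delta$, two applications of \eqref{hyp} give $(h^{-1}X'_m|X_j)_{X_0}\leq R'_m+2\delta$ for all $0\leq j\leq m$.
\end{proof}

The next lemma allows the second argument of $V$ to depend on the whole path. For $R>0$ and $j\geq0$ put
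\[
\vep_j(R)=\sup\bigl\{|b_Y(X_j,X_{j+1})-b_{X_0}(X_j,X_{j+1})|\;:\;Y\in\T,\ (Y|X_j)_{X_0}\leq R\bigr\}.
\]
The condition on $Y$ involves only its set of shortest geodesics, and $b_Y$ is continuous in $Y$. So the supremum can be restricted to a fixed countable set, and it is measurable.

\begin{lemma}\label{error}
For every $R$ we have $\E\,\vep_j(R)\to0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{sum}, the condition on $Y$ is equivalent to $(Y|X_0)_{X_j}\geq d_\Cu(X_0,X_j)-R$. By \textbf{B1}, the variable $\vep_j(R)$ has the same law as
\[
\vep'_j=\sup\bigl\{|b_Y(X_0,X_1)-b_{X_{-j}}(X_0,X_1)|\;:\;(Y|X_{-j})_{X_0}\geq d_\Cu(X_0,X_{-j})-R\bigr\}.
\]
Almost surely $X_{-j}$ converges to some $\eta\in\pa\Cu$. If $Y_j$ is any point allowed in the $j$-th supremum, then $(Y_j|X_{-j})_{X_0}\to\infty$, so $Y_j$ converges to $\eta$ as well. By Lemma \ref{forget}, $\vep'_j\to0$ almost surely. By \eqref{lip} we have $\vep'_j\leq2C_0\,d_{WP}(X_0,X_1)$, and this bound is integrable by Proposition \ref{drift}. Dominated convergence completes the proof.
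\end{proof}

\subsection{The law of large numbers}

\begin{theorem}\label{closed}
Let $S$ be closed, let the Brownian motion be stationary or start at a given point of $B$, and let $h_t\in\Mod(S)$ be tight. Put $\vp_t=\rho(w_t)h_t$. Then, in probability,
\[
\tau(\vp_t)\to\infty\quad\text{and}\quad\frac{\vol(\vp_t)}{t}\to v(f).
\]
\end{theorem}
\begin{proof}
First take the stationary motion, integer times $m$, and a constant $h_t=h$. Given $\vep>0$, choose $R$ by Lemma \ref{tight} so that $R_m\leq R$ with probability at least $1-\vep$ for all $m$. By Proposition \ref{escape} and \eqref{gap}, $d_\Cu(X_0,\vp_mX_0)\to\infty$ in probability. So for large $m$ the hypotheses of Lemma \ref{chain} hold, with $X=X_0$, on an event of probability at least $1-2\vep$. This proves that $\tau(\vp_m)\to\infty$.

On the same event $\vp_m$ is pseudo-Anosov, and every $Y=\vp_m^{-k}X_0$ with $k\geq0$ satisfies $(Y|X_j)_{X_0}\leq R+\delta$ for $0\leq j\leq m$. Decompose $b_Y-b_{X_0}$ along the chain $X_0,X_1,\dots,X_m,\vp_mX_0$. Lemma \ref{telescope} and \eqref{lip} give
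\[
|\vol(\vp_m)-V(X_m,X_0)|\leq\sum_{j=0}^{m-1}\vep_j(R+\delta)+3C_0\,d_{WP}(X_m,\vp_mX_0).
\]
The sum has expectation $o(m)$ by Lemma \ref{error}, and the last term is bounded in probability. Together with Proposition \ref{drift}, this shows that $\vol(\vp_m)/m\to v(f)$.

The conclusion now holds simultaneously for all $h$ in any finite set. Hence it holds for every tight family.

To pass to real times, note that the family $(w_s)_{0\leq s\leq1}$ is uniformly tight in $\Ga$. Indeed, $\tilde x_s$ and $w_s^{-1}\tilde x_s$ lie in a fixed compact subset of $\tilde B$ with probability close to one, uniformly in $s$, and the action of $\Ga$ is proper. By stationarity, $w_{\lfloor t\rfloor}^{-1}w_t$ is tight, and it can be absorbed in $h_t$.

Finally, let the motion start at a given point. By \textbf{B2}, the law of the shifted path $(x_{1+t})_{t\geq0}$ is at most $K$ times the stationary law, so the conclusion holds for the elements $w'_t$ defined by the shifted path. Up to the finite kernel we have $w_t=w_1w'_{t-1}$. Thus $\vp_t$ is conjugate to the product of $\rho(w'_{t-1})$ and a tight family. Both $\tau$ and $\vol$ are invariant under conjugation.
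\end{proof}

\section{Generalization to punctured surfaces}

\subsection{Branched covers}
Let $S$ have punctures. For a large integer $p$, replace every puncture by a cone point of order $p$. The fundamental group of this hyperbolic orbifold has a torsion-free characteristic subgroup of some finite index $D$. The subgroup defines a closed surface $\hat S$ and a regular branched cover, with local degree $p$ over every puncture. Lifting complex structures gives a holomorphic embedding
\[
\iota:\T(S)\to\T(\hat S).
\]
Every $\vp\in\Mod(S)$ has a lift $\hat\vp\in\Mod(\hat S)$, unique up to the deck group, and $\iota\circ\vp=\hat\vp\circ\iota$. Periodic, reducible and pseudo-Anosov classes lift to classes of the same kind. So $\vp$ is pseudo-Anosov if and only if $\hat\vp$ is.

\begin{lemma}\label{cone}
The forms $\omega_p=D^{-1}\iota^*\omega_{WP}$ increase pointwise to the Weil--Petersson form of $\T(S)$ as $p\to\infty$.
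\end{lemma}
\begin{proof}
The cotangent space at $X\in\T(S)$ consists of the holomorphic quadratic differentials $q$ with at most simple poles at the punctures. Their pull-backs are exactly the deck-invariant holomorphic quadratic differentials on $\iota(X)$, and the image of $d\iota$ is the invariant part of the tangent space. Hence the metric with K\"ahler form $\omega_p$ is dual to the Hermitian form $\int_X|q|^2/\sigma_p$, where $\sigma_p$ is the area form of the hyperbolic metric with cone angles $2\pi/p$. By the Ahlfors--Schwarz lemma, $\sigma_p$ increases with $p$ and is bounded by $\sigma$. The limit is a hyperbolic metric with a cusp at each puncture, so it equals $\sigma$. Therefore the dual forms decrease to $\int_X|q|^2/\sigma$.
\end{proof}

To compare volumes we use the following estimate. Let $M$ be a hyperbolic 3-manifold of finite volume, with disjoint horoball neighborhoods of some of its cusps. Let $M'$ be obtained by filling these cusps along slopes of length at least $\ell>2\pi$. Then $M'$ is hyperbolic and
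\begin{equation}\label{filling}
\bigl(1-(2\pi/\ell)^2\bigr)^{3/2}\vol(M)\leq\vol(M')\leq\vol(M).
\end{equation}
The upper bound is Thurston's, and the lower bound is the theorem of D.~Futer, E.~Kalfagianni and J.~Purcell \cite{FKP}.

\begin{lemma}\label{compare}
There are constants $\theta_p\to1$ such that, for every pseudo-Anosov $\vp\in\Mod(S)$,
\[
\theta_p\vol(\vp)\leq D^{-1}\vol(\hat\vp)\leq\vol(\vp).
\]
\end{lemma}
\begin{proof}
By the Margulis lemma, the mapping torus of $\vp$ has disjoint cusp neighborhoods on whose boundaries every essential curve has length at least a universal constant $\ell_0>0$. Remove the branch points from $\hat S$. The mapping torus of the lift of $\vp$ to the resulting surface is a cover of degree $D$ of the mapping torus of $\vp$. Filling it along the boundary slopes of the fiber gives the mapping torus of $\hat\vp$. Each of these slopes covers a peripheral curve of $S$ with degree $p$, so its length is at least $p\ell_0$. Now apply \eqref{filling}.
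\end{proof}

\subsection{The general formula}

\begin{theorem}\label{main}
Consider a holomorphic family of type $S$ over $B$ with non-elementary monodromy, where $S$ may have punctures. Let $\vp_t$ be either of the following.
\begin{itemize}
\item[(i)] The class $\rho(w_t)h_t$, for Brownian motion started at a point $x\in B$ and a tight family $h_t\in\Mod(S)$.
\item[(ii)] The monodromy along the Brownian bridge of duration $t$ from $x$ to $x$.
\end{itemize}
Then $\vp_t$ is pseudo-Anosov with probability tending to one, and $\vol(\vp_t)/t\to v(f)$ in probability.
\end{theorem}
\begin{proof}
(i) By Theorem \ref{closed} we may assume that $S$ has punctures. Fix a large $p$. Let $\hat\Ga$ be the group of pairs consisting of an element $\gamma\in\Ga$ and a lift of $\rho(\gamma)$. It surjects onto $\Ga$ with finite kernel, its image in $\Mod(\hat S)$ is non-elementary, and $\iota\circ f$ is equivariant. Lifts of $h_t$ form a tight family. So Theorem \ref{closed} applies and gives, in probability,
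\begin{equation}\label{lifted}
\tau(\hat\vp_t)\to\infty,\qquad\frac{\vol(\hat\vp_t)}{Dt}\to v_p=\frac r2\;\frac{\int_Bf^*\omega_p\wedge\omega^{r-1}}{\int_B\omega^r}.
\end{equation}
In particular $\vp_t$ is pseudo-Anosov with probability tending to one. By Lemma \ref{compare}, for every $\vep>0$ the inequalities
\[
v_p-\vep\leq\vol(\vp_t)/t\leq\theta_p^{-1}v_p+\vep
\]
hold with probability tending to one. As $p\to\infty$ we have $\theta_p\to1$, and $v_p\to v(f)$ by Lemma \ref{cone} and monotone convergence.

(ii) Let $t\geq2$. We have $p_t(x,x)\geq1$, since it is the squared $L^2$ norm of the probability density $p_{t/2}(x,\,\cdot\,)$. On the interval $[0,t-1]$ the bridge has density $p_1(x_{t-1},x)/p_t(x,x)\leq K$ with respect to Brownian motion. Hence, for the bridge, the conclusion holds for $\rho(w_{t-1})h$ with any fixed $h$, and so with any tight family. The monodromy is $\rho(w_{t-1})$ times an element which is determined by the path over $[t-1,t]$. The law of the time reversal of this last piece is at most $K$ times the law of Brownian motion from $x$ on $[0,1]$. So these elements form a tight family.
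\end{proof}

\section{Brownian braids}

We evaluate $v(f)$ by means of Wolpert's formula \cite{W1,W2}. For a family over a Riemann surface $P$ of finite type it reads, in our normalization,
\begin{equation}\label{wolpert}
\int_Pf^*\omega_{WP}=\pi^2\deg_P\kappa_1.
\end{equation}
Here $\kappa_1$ is the Arbarello--Cornalba class on $\overline{\mathcal M}_{g,n}$. The degree is computed after a finite base change which orders the punctures and gives a stable model, and it is then divided by the degree of the base change. For the standard relations among $\kappa_1$, the classes $\psi_i$ and the boundary divisors, see \cite{ACG}.

\subsection{Loops on a closed surface}

\begin{theorem}\label{surface}
Let $\Sigma$ be a closed connected oriented Riemannian surface of genus $g$ and area $A$, and let $n\geq1$ satisfy $2g-3+n>0$. Let $L_t\subset\Sigma\times(\RR/t\ZZ)$ be the union of the graphs of $n$ independent Brownian loops of duration $t$, based at distinct points. Then the complement of $L_t$ is hyperbolic with probability tending to one, and \eqref{II} holds.
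\end{theorem}
\begin{proof}
The product metric on $\bar B=\Sigma^n$ is K\"ahler. Let $B$ be the complement of the diagonals, with the family of surfaces $\Sigma\setminus\{z_1,\dots,z_n\}$. The $n$ loops form a Brownian bridge in $\bar B$, and the complement of $L_t$ is the mapping torus of its monodromy. The monodromy group contains the point-pushing subgroup. This subgroup is not virtually cyclic and contains pseudo-Anosov elements \cite{Kra}, so it is non-elementary.

Let $P$ be a curve on which $z_i$ varies and the other points are fixed. It is a fiber of the map which forgets $z_i$, and $\kappa_1-\psi_i$ is a pull-back under this map. Hence
\[
\deg_P\kappa_1=\deg_P\psi_i=2g-2+(n-1).
\]
By \eqref{wolpert} and Fubini's theorem, each of the $n$ terms of $e=\frac12\sum\|\pa f/\pa z_i\|^2$ has mean value $\pi^2(2g-3+n)/2A$. Now apply Theorem \ref{main}(ii).
\end{proof}

\subsection{Homogeneous families}
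Let $\bar B=\PP^{N-1}$, $N\geq2$, with the Fubini--Study metric induced by the unit sphere of $\CC^N$. Lines have area $\pi$ in this metric. Let $Z_t$ be Brownian motion in $\CC^N$ with $Z_0\neq0$ and $[Z_0]\in B$. Let $\vp_t$ be the monodromy of the path $([Z_s])_{0\leq s\leq t}$, closed up as in Section 3.1 and multiplied by a tight family.

\begin{proposition}\label{homogeneous}
Let $\kappa$ be the degree of $\kappa_1$ on a generic line of $\PP^{N-1}$. Then $\vp_t$ is pseudo-Anosov with probability tending to one, and
\[
\frac{\vol(\vp_t)}{\log t}\to\frac{\pi\kappa}{4}\quad\text{in probability}.
\]
If $S$ has punctures, then also $\tau(\hat\vp_t)\to\infty$ in probability for any fixed cover $\hat S$ from Section 5.1.
\end{proposition}
\begin{proof}
By Crofton's formula, the ratio of the integrals in \eqref{III} is $1/\pi$ times the average of $\int_Pf^*\omega_{WP}$ over all lines $P$. By \eqref{wolpert} we get $v(f)=(N-1)\pi\kappa/2$.

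The skew-product decomposition gives $[Z_t]=x_{H_t}$, where $H_t=\int_0^t|Z_s|^{-2}ds$ and $x$ is a Brownian motion on $\PP^{N-1}$ independent of $|Z|$. By It\^o's formula,
\[
\log|Z_t|=\log|Z_0|+W_{H_t}+(N-1)H_t
\]
for a real Brownian motion $W$. Since $\log|Z_t|/\log t\to1/2$ in probability and $W_s/s\to0$ almost surely, we have $H_t/\log t\to1/(2N-2)$ in probability. By independence, Theorem \ref{main}(i) and \eqref{lifted} can be applied at the time $H_t$, first with a fixed element $h$ and then with a tight family.
\end{proof}

\begin{corollary}
Let the coefficients of a smooth plane curve of degree $d\geq4$ perform independent complex Brownian motions. Then the closed mapping tori of $\vp_t$ satisfy
\[
\frac{\vol(\vp_t)}{\log t}\to\frac{3\pi}4(d-1)(d-3)\quad\text{in probability}.
\]
\end{corollary}
\begin{proof}
A generic line is a Lefschetz pencil. Its monodromy is infinite and irreducible, as it is for every non-isotrivial family over a curve \cite{Sh}. So it contains a pseudo-Anosov element \cite{Iv}. It also contains Dehn twists, and hence it is non-elementary. The total space of the pencil is $\PP^2$ blown up at $d^2$ points, and $2g-2=d(d-3)$. Therefore $\kappa=9-d^2+8(g-1)=3(d-1)(d-3)$.
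\end{proof}

\subsection{Braids in the plane}
Consider a path of $n$-point subsets of $\CC$, defined on $[0,t]$. Join the initial configuration to $\{1,\dots,n\}$ by a fixed path. Join the final configuration to $\{1,\dots,n\}$ by moving the point with the $i$-th smallest real part linearly to $i$. This gives a braid $\beta_t$, with closure $L_t\subset S^3$.

\begin{theorem}\label{planar}
Let $n\geq3$, and let the $n$ moving points be either of the following.
\begin{itemize}
\item[(i)] Independent planar Brownian motions, started at distinct points.
\item[(ii)] The eigenvalues of an $n\times n$ matrix with independent complex Brownian entries, started at a matrix with simple spectrum.
\end{itemize}
Then the link $L_t$ is hyperbolic with probability tending to one, and \eqref{I} holds.
\end{theorem}
\begin{proof}
Let $S$ be the sphere with $n+1$ punctures, one of which is $\infty$. The points define a family of type $S$ over the locus $B\subset\PP^{N-1}$ where they are distinct. Here $N=n$ in case (i) and $N=n^2$ in case (ii). In both cases the monodromy contains the pure mapping class group, so it is non-elementary.

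Let $\vp_t\in\Mod(S)$ be the image of $\beta_t$. We check that the closing rule is allowed in Proposition \ref{homogeneous}. Scaling the final configuration by a positive number does not change $\beta_t$, so we may assume that $|Z_t|=1$. If $\operatorname{Re}z\geq0$, $k\geq1$ and $0\leq s\leq1$, then
\[
|(1-s)z+sk|^2\geq(1-s)^2|z|^2+s^2.
\]
So, when $[Z_t]$ ranges over a compact subset of $B$, the closing paths have bounded length and stay uniformly away from collisions. The markings that they define give a relatively compact subset of $\T(S)$. With probability close to one, uniformly for large $t$, the point $[Z_t]$ lies in such a compact set and its lift to $F$ lies in a compact subset of $\tilde B$. Since $\Mod(S)$ acts properly on $\T(S)$, the two markings of the final surface differ by a tight family. The fixed initial path contributes a constant factor, which is moved to the right by conjugation.

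Next we compute $\kappa$. On $\overline{\mathcal M}_{0,n+1}$ we have
\[
\kappa_1=\sum_{2\leq j\leq(n+1)/2}\frac{(j-1)(n-j)}{n}\,\Delta_j,
\]
where $\Delta_j$ is the sum of the boundary divisors which separate $j$ of the marked points from the others. In both cases a generic line avoids the locus of codimension two where more than one pair of points coincide. The discriminant $\prod_{i<j}(z_i-z_j)^2$ is a homogeneous polynomial of degree $n(n-1)$ on $\CC^N$. At a collision of $z_i$ and $z_j$, their difference is a local equation of the boundary divisor. So the line meets only $\Delta_2$, with total multiplicity $n(n-1)/2$, and
\[
\kappa=\frac{n-2}{n}\cdot\frac{n(n-1)}2=\frac{(n-1)(n-2)}2.
\]
Proposition \ref{homogeneous} now gives $\vol(\vp_t)/\log t\to\pi(n-1)(n-2)/8$.

The mapping torus of $\vp_t$ is the complement in $S^3$ of $L_t$ together with the braid axis. To obtain $S^3\setminus L_t$ we fill the cusp of $\infty$ along a slope which meets the boundary of the fiber once. The length of this slope on the maximal cusp torus is at least the height of the torus, that is, its area divided by the length of the fiber boundary. By the theorem of D.~Futer and S.~Schleimer \cite{FS}, this height is at least $c\,\tau_{\mathcal A}(\vp_t)$. Here $c>0$ depends only on $S$, and $\tau_{\mathcal A}$ is the stable translation length in the graph of essential arcs with an endpoint at $\infty$.

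Fix a cover $\hat S$ from Section 5.1. Given such an arc, take the essential boundary curves of a regular neighborhood of the arc and its endpoints, and lift them to $\hat S$. Since $n\geq3$, we get a non-empty set of vertices of the curve graph of $\hat S$. This assignment is equivariant, and disjoint arcs give curves with bounded intersection numbers. Hence $\tau(\hat\vp_t)\leq C'\tau_{\mathcal A}(\vp_t)$ for a constant $C'$ depending only on the cover. By Proposition \ref{homogeneous}, the length of the filling slope tends to infinity in probability. By \eqref{filling}, the link $L_t$ is hyperbolic with probability tending to one, and $\vol(S^3\setminus L_t)/\vol(\vp_t)\to1$ in probability.
\end{proof}

\begin{thebibliography}{BCM}

\bibitem[ACG]{ACG} E.~Arbarello, M.~Cornalba, and P.~Griffiths, \emph{Geometry of algebraic curves, Vol.~II}, Springer, 2011.

\bibitem[Br1]{Br1} J.~Brock, \emph{Continuity of Thurston's length function}, Geom. Funct. Anal. \textbf{10} (2000), 741--797.

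\bibitem[Br2]{Br2} J.~Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. \textbf{16} (2003), 495--535.

\bibitem[BB]{BB} J.~Brock and K.~Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res. Lett. \textbf{23} (2016), 649--674.

\bibitem[BCM]{BCM} J.~Brock, R.~Canary, and Y.~Minsky, \emph{The classification of Kleinian surface groups, II: The ending lamination conjecture}, Ann. of Math. \textbf{176} (2012), 1--149.

\bibitem[DD]{DD} J.~Daniel and B.~Deroin, \emph{Lyapunov exponents of the Brownian motion on a K\"ahler manifold}, Math. Res. Lett. \textbf{26} (2019), 501--536.

\bibitem[DT]{DT} N.~Dunfield and W.~Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006), 457--521.

\bibitem[EKZ]{EKZ} A.~Eskin, M.~Kontsevich, and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014), 207--333.

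\bibitem[Fo]{Fo} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002), 1--103.

\bibitem[FKP]{FKP} D.~Futer, E.~Kalfagianni, and J.~Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. \textbf{78} (2008), 429--464.

\bibitem[FS]{FS} D.~Futer and S.~Schleimer, \emph{Cusp geometry of fibered 3-manifolds}, Amer. J. Math. \textbf{136} (2014), 309--356.

\bibitem[Gr]{Gr} J.-C.~Gruet, \emph{On the length of the homotopic Brownian word in the thrice punctured sphere}, Probab. Theory Related Fields \textbf{111} (1998), 489--516.

\bibitem[Iv]{Iv} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem[Kl]{Kl} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. \textbf{16} (2022), 705--723.

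\bibitem[KM]{KM} S.~Kojima and G.~McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018), 2403--2426.

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Lyapunov exponents and Hodge theory}, The mathematical beauty of physics, World Scientific, 1997, 318--332.

\bibitem[Kra]{Kra} I.~Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. \textbf{146} (1981), 231--270.

\bibitem[KS]{KS} K.~Krasnov and J.-M.~Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. \textbf{279} (2008), 637--668.

\bibitem[LM]{LM} T.~Lyons and H.~McKean, \emph{Winding of the plane Brownian motion}, Adv. in Math. \textbf{51} (1984), 212--225.

\bibitem[MT]{MT} J.~Maher and G.~Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. \textbf{742} (2018), 187--239.

\bibitem[Mas]{Mas} H.~Masai, \emph{Compactification and distance on Teichm\"uller space via renormalized volume}, preprint, 2021.

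\bibitem[MM]{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem[Ne]{Ne} S.~Nechaev, \emph{Statistics of knots and entangled random walks}, World Scientific, 1996.

\bibitem[NGV]{NGV} S.~Nechaev, A.~Grosberg, and A.~Vershik, \emph{Random walks on braid groups: Brownian bridges, complexity and statistics}, J. Phys. A \textbf{29} (1996), 2411--2433.

\bibitem[Nu]{Nu} E.~Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 309--318.

\bibitem[PY]{PY} J.~Pitman and M.~Yor, \emph{Asymptotic laws of planar Brownian motion}, Ann. Probab. \textbf{14} (1986), 733--779.

\bibitem[Ri]{Ri} I.~Rivin, \emph{Statistics of random 3-manifolds occasionally fibering over the circle}, preprint, 2014.

\bibitem[Sch]{Sch} J.-M.~Schlenker, \emph{The renormalized volume and the volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. \textbf{20} (2013), 773--786.

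\bibitem[Sh]{Sh} H.~Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. \textbf{122} (1997), 541--549.

\bibitem[Sp]{Sp} F.~Spitzer, \emph{Some theorems concerning 2-dimensional Brownian motion}, Trans. Amer. Math. Soc. \textbf{87} (1958), 187--197.

\bibitem[TT]{TT} L.~Takhtajan and L.-P.~Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. \textbf{239} (2003), 183--240.

\bibitem[Vi]{Vi} G.~Viaggi, \emph{Volumes of random 3-manifolds}, J. Topol. \textbf{14} (2021), 504--537.

\bibitem[W1]{W1} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990), 417--472.

\bibitem[W2]{W2} S.~Wolpert, \emph{Cusps and the family hyperbolic metric}, Duke Math. J. \textbf{138} (2007), 423--443.

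\end{thebibliography}
\end{document}
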